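\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\Gm}{\mathbb{G}_{\mathrm m}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fm}{\mathfrak{m}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Nm}{Nm}

\begin{document}
\title{Families of Unit Equations and\\ Integral Points on Covers of Tori}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $f_0,\ldots,f_n$ be nonconstant polynomials over a number field without a common zero. We prove that the solutions of $f_1(t)u_1+\cdots+f_n(t)u_n=f_0(t)$ in an $S$-integer $t$ and $S$-units $u_i$ are never Zariski dense. This was known only under restrictions on the degrees, by work of Corvaja and Zannier, of Levin, of Huang, Levin and Xiao, and of Wang and Xiao. We also prove that integral points are not dense on the complement of $n+r$ ample divisors in general position on an $n$-fold, when their classes have rank $r\geq 2$. The main tool is the Subspace Theorem, from which we deduce that dense integral points on a cover of a torus force certain monomial valuations to extend uniquely.
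\end{abstract}

\section{Introduction}
In this article we prove the degeneracy of the solutions of the one-parameter family of unit equations
\[
f(t)u+g(t)v=h(t),
\]
and of its analogue with any number of terms, for nonconstant polynomials of arbitrary degrees. Here $t$ is an $S$-integer and $u,v$ are $S$-units. The solutions are integral points on a variety that has as many independent units as its dimension. With one more unit, degeneracy would follow from Laurent's theorem \cite{La}. Without it, the variety is a generically finite cover of a torus, and for such covers the Lang--Vojta conjecture is open in general. We find two conditions that any such cover must satisfy if its integral points are dense. They suffice for the families of unit equations, and they also apply to complements of ample divisors.

Our theorem on unit equations contains results of Corvaja and Zannier \cite{CZ06,CZ10}, Levin \cite{Le06}, Huang, Levin and Xiao \cite{HLX}, and Wang and Xiao \cite{WX}, each of which requires an equality or an inequality among the degrees. For ample divisors in general position whose classes have rank at least two, we lower by one a bound of Vojta \cite{Vo} and of Noguchi and Winkelmann \cite{NW}. We also improve the numerical criteria of \cite{HLX,WX} for $n+1$ divisors through a common point.

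\section{Results}
Let $k$ be a number field and let $S$ be a finite set of places of $k$ that includes the archimedean ones. We write $\cO_S$ for the ring of $S$-integers. Varieties are geometrically integral, varieties and divisors are defined over $k$, and intersections of divisors are regarded as sets of $\bar k$-points. If $U$ is an affine variety, a set $R\subset U(k)$ is \emph{$S$-integral} if each regular function on $U$ has a nonzero constant multiple that maps $R$ into $\cO_S$. Divisors on a variety of dimension $n$ are \emph{in general position} if no $n+1$ of them have a common point.

There are three main theorems.

\begin{theorem}\label{unit}
Let $n\geq1$, and let $f_0,\ldots,f_n\in k[t]$ be nonconstant polynomials with no zero common to all of them. Then the solutions of
\begin{equation}\label{family}
f_1(t)u_1+\cdots+f_n(t)u_n=f_0(t),\qquad t\in\cO_S,\quad u_1,\ldots,u_n\in\cO_S^*,
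\end{equation}
are not Zariski dense in the hypersurface of $\mathbb{A}^1\times\Gm^n$ defined by this equation.
\end{theorem}

\begin{theorem}\label{rank}
Let $X$ be a normal projective variety of dimension $n\geq2$. Let $D_1,\ldots,D_q$ be ample effective Cartier divisors in general position on $X$, whose numerical classes span a space of dimension $r\geq2$. If $q\geq n+r$, then no $S$-integral set on $X\setminus\bigcup D_i$ is Zariski dense.
\end{theorem}

\begin{theorem}\label{common}
Let $X$ be a normal projective variety of dimension $n\geq2$. Let $D_0,\ldots,D_n$ be ample effective Cartier divisors with proportional numerical classes, any $n$ of which meet in a finite set. Suppose that $Z=D_0\cap\cdots\cap D_n$ is nonempty. If $X\setminus\bigcup D_i$ has a Zariski-dense $S$-integral set, then $\#Z\leq2$, and some $n$ of the divisors have no common point outside $Z$.
\end{theorem}

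Put $d_i=\deg f_i$. For $n=2$, equation \eqref{family} was treated by Corvaja and Zannier \cite{CZ06,CZ10} when $d_0=d_1=d_2$, and by Levin \cite{Le06} when $d_1+d_2=d_0$. Huang, Levin and Xiao \cite[Theorem 1.6]{HLX} proved Theorem \ref{unit} for $n=2$ when $\max(d_i+1)<\frac95\min d_i$. For general $n$, Wang and Xiao \cite[Theorems 1.14 and 1.15]{WX} proved it when all the degrees are equal, and when
\[
\max_i\,(d_i+1)<\frac{(n+1)^n}{(n+1)^n-n^n}\,\min_i d_i.
\]
Constant polynomials must be excluded, as the equation $u_1+u_2=t$ shows. The equation $u_1+u_2=t^2-1$ is a well-known open case of the Lang--Vojta conjecture, and our method does not settle it.

The theorems are proved in Section \ref{proofs}. We first record a consequence of each.

\begin{corollary}\label{param}
Let $f,g,h\in k[t]$ be nonconstant polynomials with no zero common to all three. All but finitely many solutions $(t,u,v)\in\cO_S\times(\cO_S^*)^2$ of $f(t)u+g(t)v=h(t)$ arise by specializing $z$ in one of finitely many identical solutions
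\[
t=p(z),\qquad u=az^l,\qquad v=bz^m,
\]
where $p\in\bar k[z,z^{-1}]$, $a,b\in\bar k^*$ and $l,m\in\ZZ$.
\end{corollary}

\begin{corollary}\label{picard}
On a smooth projective variety of dimension $n\geq2$ and Picard number two, the complement of $n+2$ ample effective divisors in general position has no Zariski-dense $S$-integral set.
\end{corollary}

Levin \cite[Conjecture 5.4A]{Le09} conjectured this non-density for every Picard number. In the notation of Theorem \ref{rank}, it was known for $q>n+r$ by Vojta \cite{Vo} and Noguchi and Winkelmann \cite{NW}, which covers Picard number one, and for $q\geq2n$ by Autissier \cite{Au}. Theorem \ref{rank} improves both bounds when $2\leq r<n$. It fails for $r=1$, as one sees from the coordinate hyperplanes of $\PP^n$.

\begin{corollary}\label{half}
Let $X$, $D_0,\ldots,D_n$ and $Z\neq\emptyset$ be as in Theorem \ref{common}. Suppose that, for any $n$ of the divisors, their local intersection number at each point of $Z$ is less than half of their total intersection number. Then no $S$-integral set on $X\setminus\bigcup D_i$ is Zariski dense.
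\end{corollary}

This was proved with $4/9$ in place of $1/2$ for plane curves in \cite[Theorem 1.5]{HLX}, and with $(n/(n+1))^n$ for properly intersecting divisors in \cite{WX}. Those papers also obtain an exceptional set independent of the $S$-integral set, which we do not claim here.

\begin{proof}[Proof of the corollaries]
By Theorem \ref{unit}, all but finitely many of the solutions in Corollary \ref{param} lie on finitely many irreducible curves, each containing infinitely many solutions. By Siegel's theorem, the normalization of each curve is isomorphic over $\bar k$ to $\Gm$ or to $\mathbb{A}^1\supset\Gm$. Restricting $t,u,v$ to $\Gm$ gives the stated form. Corollary \ref{picard} follows from Theorem \ref{rank} if the classes have rank two, and from \cite{Vo} (see Lemma \ref{reduction}) if they have rank one. Under the hypothesis of Corollary \ref{half}, $n$ of the divisors can meet only in $Z$ only if $\#Z\geq3$, so Theorem \ref{common} applies.
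\end{proof}

\section{A Reformulation in Terms of Valuations}\label{reform}
In this section we replace a dense set of integral points by finitely many valuations of the function field. All valuations are real-valued and trivial on $k$.

Let $U$ be a variety of dimension $n\geq1$, let $F=k(U)$, and let $u_1,\ldots,u_n$ be algebraically independent units on $U$. Put
\[
A=k[u_1^{\pm1},\ldots,u_n^{\pm1}],\qquad K=k(u_1,\ldots,u_n),\qquad d=[F:K],
\]
and let $B$ be the integral closure of $A$ in $F$. Suppose that $R\subset U(k)$ is Zariski dense and that every $u_j$ maps $R$ into $\cO_S^*$. For an $S$-integral set on an affine variety, the last condition holds after enlarging $S$.

There are only countably many closed subsets of $U$ defined over $k$. So $R$ contains a sequence with only finitely many terms in each proper closed subset. From now on $P$ runs through such a sequence. We normalize the absolute values so that the product formula holds and $h(x)=\sum_v\log\max_j|x_j|_v$ is the logarithmic height. Put
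\[
h(P)=h(1:u_1(P):\cdots:u_n(P)).
\]
Then $h(P)\to\infty$ by Northcott's theorem. Each $g\in F^*$ is defined and nonzero at almost all $P$, and $h(g(P))=O(h(P))$ because $g$ is algebraic over $K$. Since $F$ is countable, we may pass to a subsequence along which all the limits
\begin{align*}
\nu_v(g)&=-\lim_P\frac{\log|g(P)|_v}{h(P)}\qquad(v\in S),\\
N(g_1,\ldots,g_p)&=-\lim_P\frac1{h(P)}\sum_{v\notin S}\log\max_j|g_j(P)|_v
\end{align*}
exist, for $g,g_1,\ldots,g_p\in F^*$. They are finite, and each $\nu_v$ is a valuation of $F$. Valuations attached in this way to points of large height go back at least to Robinson and Roquette \cite{RR}.

If $b\in B$, then $\sum_{v\notin S}\log^+|b(P)|_v$ is bounded. It follows that $N(g_1,\ldots,g_p)$ depends only on the fractional ideal $\fa=\sum Bg_j$, and we denote it by $N(\fa)$. For nonzero fractional ideals we have
\begin{equation}\label{Nrules}
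N(\fa\fb)=N(\fa)+N(\fb),\qquad N(\fa)\geq N(\fb)\ \text{ if }\fa\subset\fb,\qquad N(g)=-\sum_{v\in S}\nu_v(g),
\end{equation}
the last by the product formula. In particular $N(\fa)\geq0$ if $\fa\subset B$.

For $v\in S$, let
\[
w_v=(\nu_v(u_1),\ldots,\nu_v(u_n))\in\RR^n,\qquad \mu_v=\min(0,\nu_v(u_1),\ldots,\nu_v(u_n)).
\]
Since the $u_j(P)$ are $S$-units,
\begin{equation}\label{balance}
\sum_{v\in S}w_v=0,\qquad \sum_{v\in S}\mu_v=-1.
\end{equation}
For $\delta=\sum c_mu^m\in A$, put $\Supp\delta=\{m\in\ZZ^n\mid c_m\neq0\}$. Let $\omega_v$ be the \emph{monomial valuation} of $K$ with weights $w_v$, defined by
\[
\omega_v(\delta)=\min_{m\in\Supp\delta}\langle m,w_v\rangle.
\]
Clearly $\nu_v\geq\omega_v$ on $A$. The next theorem is the common source of our main results.

\begin{theorem}\label{val}
In the situation above, the following hold.
\begin{enumerate}
\item[\rm(a)] For each $v\in S$, the valuation $\omega_v$ has exactly one extension to $F$, and this extension is $\nu_v$.
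\item[\rm(b)] For every nonzero fractional ideal $\fa$ of $B$ we have $N(\fa)=\sum_\fp\ord_\fp(\fa)N(\fp)$, where $\fp$ runs over the primes of height one. If $\fp$ lies over the prime $\delta A$ with residue degree $f_\fp$, then
\[
N(\fp)=\frac{f_\fp}{d}\,N(\delta).
\]
\end{enumerate}
\end{theorem}

For $d=1$, part (a) is a form of Evertse's inequality for sums of $S$-units \cite{Ev}, and part (b) is a form of the gcd theorems of Corvaja and Zannier \cite{CZ05a} and Levin \cite{Le19}. For $d>1$, part (a) is related to the results of \cite{CZ05b}, where a branch of the cover is given by a convergent power series. We apply the Subspace Theorem to filtered spaces of functions, as in \cite{CZ04,RV}, and we use the degree of a filtered space as in \cite{FW}. The use of spaces of monomials that are almost stable under multiplication goes back to Steinmetz \cite{St}.

We use the Subspace Theorem of Schmidt and Schlickewei in the following form \cite[Theorem 7.2.2]{BG}.

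\begin{lemma}[Subspace Theorem]\label{subspace}
For each $v\in S$, let $L_{v,1},\ldots,L_{v,p}$ be linearly independent linear forms in $p$ variables over $k$, and let $\varepsilon>0$. Then all $x\in\PP^{p-1}(k)$ outside a finite union of hyperplanes satisfy
\[
\sum_{v\in S}\sum_{j=1}^p\log\frac{\max_i|x_i|_v}{|L_{v,j}(x)|_v}\leq(p+\varepsilon)h(x).
\]
\end{lemma}

A \emph{filtration} on a finite-dimensional $k$-vector space $V$ is a function $\varphi:V\to\RR\cup\{\infty\}$, infinite exactly at $0$, such that each set $V^{\geq t}=\{\varphi\geq t\}$ is a subspace. Its degree is
\[
\deg(V,\varphi)=\sum_{t\in\RR}t\dim(V^{\geq t}/V^{>t}).
\]
This is the largest sum of the values of $\varphi$ on a basis of $V$. Hence $\varphi\geq\psi+c$ implies $\deg(V,\varphi)\geq\deg(V,\psi)+c\dim V$. A subspace $W$ carries the restricted filtration, and $V/W$ carries the filtration given by the largest value on a coset. The associated graded spaces form an exact sequence, so
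\begin{equation}\label{additive}
\deg(V,\varphi)=\deg(W,\varphi)+\deg(V/W,\varphi).
\end{equation}
For a family $\varphi=(\varphi_v)_{v\in S}$ of filtrations we write $\deg_\varphi V=\sum_{v\in S}\deg(V,\varphi_v)$.

\begin{lemma}\label{slope}
If $V$ is a nonzero finite-dimensional $k$-subspace of a fractional ideal $\fa$, then
\[
\deg_\nu V+N(\fa)\dim V\leq0.
\]
\end{lemma}

\begin{proof}
Fix a basis $g_1,\ldots,g_p$ of $V$. For each $v\in S$, choose a basis $g_{v,1},\ldots,g_{v,p}$ with $\sum_j\nu_v(g_{v,j})=\deg(V,\nu_v)$, and write it as a system of linear forms in the $g_i$. Any hyperplane contains $x=(g_1(P):\cdots:g_p(P))$ for only finitely many $P$. So Lemma \ref{subspace} gives, for almost all $P$,
\[
-\sum_{v\in S}\sum_j\log|g_{v,j}(P)|_v\leq p\sum_{v\notin S}\log\max_i|g_i(P)|_v+\varepsilon h(x).
\]
Here $h(x)=O(h(P))$. We divide by $h(P)$, take the limit, and let $\varepsilon\to0$. This gives $\deg_\nu V\leq-pN(g_1,\ldots,g_p)\leq-pN(\fa)$.
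\end{proof}

\begin{proof}[Proof of Theorem \ref{val}]
For a finite set $\Omega\subset\ZZ^n$, let $\Lambda(\Omega)$ be the span of the monomials with exponents in $\Omega$. By \eqref{balance}, $\deg_\omega\Lambda(\Omega)=0$. Put $\Lambda_m=\Lambda([-m,m]^n\cap\ZZ^n)$ and $\lambda_m=\dim\Lambda_m=(2m+1)^n$.

Choose a basis $z_1=1,z_2,\ldots,z_d\in B$ of $F$ over $K$, and put
\[
M=\bigoplus_j Az_j,\qquad V_m=\bigoplus_j\Lambda_mz_j,\qquad \varphi_v\Bigl(\sum_jc_jz_j\Bigr)=\min_j\omega_v(c_j)\quad(c_j\in K).
\]
Then $\deg_\varphi V_m=0$. There is a constant $C_0\geq0$ with $\nu_v\geq\varphi_v-C_0$ on $M$ for all $v\in S$. Put $C_1=dC_0\#S$.

(a) Fix $v\in S$ and a nonzero $g\in M$, and let $\gamma=\nu_v(g)-\varphi_v(g)$. Choose $c$ with $g\in V_c$, so that $W=g\Lambda_{m-c}$ is a subspace of $V_m$ for $m\geq c$. For $b\in\Lambda_{m-c}$,
\[
\nu_v(bg)\geq\omega_v(b)+\nu_v(g)=\varphi_v(bg)+\gamma.
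\]
We use this estimate on $W$ at the place $v$. On $V_m/W$, and on $V_m$ at the other places, we use the bound involving $C_0$. By \eqref{additive} and Lemma \ref{slope} with $\fa=B$,
\[
0\geq\deg_\nu V_m\geq\gamma\lambda_{m-c}-C_1\lambda_m.
\]
Letting $m\to\infty$ gives $\gamma\leq C_1$. The constant does not depend on $g$, so
\begin{equation}\label{compare}
|\nu_v(g)-\varphi_v(g)|\leq C_1
\end{equation}
for all nonzero $g\in M$. Applying this to the powers of an element of $A$, we find that $\nu_v=\omega_v$ on $A$, and hence on $K$. Clearing denominators, we obtain \eqref{compare} for all $g\in F^*$.

If $\nu'$ is any extension of $\omega_v$ to $F$, then $\nu'\geq\varphi_v+\min_j\nu'(z_j)$. By \eqref{compare}, the homomorphism $\nu'-\nu_v:F^*\to\RR$ is bounded below. It is therefore zero.

(b) We first show that $N(\fc)=0$ for every ideal $\fc\subset B$ that is contained in no prime of height one. We may assume $\fc\neq B$. Then $A/(\fc\cap A)$ has Krull dimension at most $n-2$, so $V=\fc\cap\Lambda_m$ has codimension $O(m^{n-2})$ in $\Lambda_m$. The values of $\omega_v$ on $\Lambda_m\setminus\{0\}$ are $O(m)$. By (a) and \eqref{additive},
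\[
\deg_\nu V=-\deg_\omega(\Lambda_m/V)=O(m^{n-1}).
\]
As $\dim V\sim(2m)^n$, Lemma \ref{slope} gives $N(\fc)\leq0$, and so $N(\fc)=0$.

If $\fa$ and $\fb$ have the same order at every prime of height one, this applies to $\fc=\{b\in B\mid b\fb\subset\fa\}$. Thus $N(\fb)=N(\fc\fb)\geq N(\fa)$, and by symmetry $N(\fa)=N(\fb)$. Together with \eqref{Nrules}, this proves the first formula in (b).

Now let $\fp$ lie over $\delta A$. Fix $\ell\geq1$ and put $\fa=\{b\in B\mid\ord_\fp b\geq\ell\}$, so that $N(\fa)=\ell N(\fp)$. The $A$-module $M/(M\cap\fa)$ embeds in $B_\fp/\fp^\ell B_\fp$, which has length $\ell f_\fp$ over the discrete valuation ring $A_{(\delta)}$. The $A_{(\delta)}$-module that it generates is therefore isomorphic to $\bigoplus_{j=1}^pA_{(\delta)}/(\delta^{a_j})$, where $\sum a_j\leq\ell f_\fp$. Clearing denominators, we obtain an $A$-linear map
\[
\theta:M\longrightarrow Y=\bigoplus_{j=1}^pA/(\delta^{a_j})
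\]
with kernel $M\cap\fa$, whose image contains $bY$ for some $b\in A$ prime to $\delta$. Multiplication by $b$ is injective on $Y$.

Let $Y_m$ be the image of $\Lambda_m^p$ in $Y$. We filter $\Lambda_m^p$ by the minimum of $\omega_v$ over the coordinates, and give $Y_m$ the quotient filtration $\tau_v$. The values of $\tau_v$ on $Y_m\setminus\{0\}$ are $O(m)$. For large $m$ we have $\Lambda_m\cap\delta^{a_j}A=\delta^{a_j}\Lambda(\Omega_j)$, where $\Omega_j$ is a box whose sides are shorter than those of $[-m,m]^n$ by constants. Hence $\dim Y_m$ is eventually a polynomial in $m$ of degree at most $n-1$, and \eqref{additive} gives
\begin{equation}\label{degY}
\deg_\tau Y_m=-\sum_ja_j\,\#\Omega_j\sum_{v\in S}\omega_v(\delta)\leq\ell f_\fp N(\delta)\lambda_m.
\end{equation}

Lift $\theta$ to an $A$-linear map $M\to A^p$. We see that there are constants $c$ and $C$, independent of $m$, such that
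\[
bY_{m-c}\subset\theta(V_m)\subset Y_{m+c},\qquad \tau_v(\theta(x))\geq\varphi_v(x)-C\quad(x\in V_m),
\]
where $\tau_v$ is taken on $Y_{m+c}$. In particular $\theta(V_m)$ has dimension $O(m^{n-1})$, and codimension $O(m^{n-2})$ in $Y_{m+c}$. Put $V_m'=V_m\cap\fa$. Then
\begin{align*}
-\deg_\varphi V_m'=\deg_\varphi(V_m/V_m')&\leq\deg_\tau\theta(V_m)+O(m^{n-1})\\
&=\deg_\tau Y_{m+c}+O(m^{n-1}).
\end{align*}
With \eqref{degY} and $\nu_v\geq\varphi_v-C_0$, this yields
\[
\deg_\nu V_m'\geq-\bigl(\ell f_\fp N(\delta)+C_1\bigr)\lambda_m+O(m^{n-1}).
\]
Since $\dim V_m'\sim d\lambda_m$, Lemma \ref{slope} gives
\[
d\ell N(\fp)\leq\ell f_\fp N(\delta)+C_1.
\]
The constant $C_1$ does not depend on $\ell$, so $N(\fp)\leq f_\fp N(\delta)/d$.

Finally, let $\fp$ run over the primes above $\delta A$, and put $e_\fp=\ord_\fp\delta$. Then $\sum e_\fp N(\fp)=N(\delta)$ by the first formula in (b), while $\sum e_\fp f_\fp=d$. So each of these inequalities is an equality.
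\end{proof}

By (a) and \eqref{balance}, for $\delta\in A\setminus\{0\}$ and any $m\in\Supp\delta$ we have
\[
N(\delta)=\sum_{v\in S}\bigl(\langle m,w_v\rangle-\omega_v(\delta)\bigr).
\]
Every term is nonnegative, so
\begin{equation}\label{flat}
N(\delta)=0\iff\langle\,\cdot\,,w_v\rangle\text{ is constant on }\Supp\delta\text{ for every }v\in S.
\end{equation}

\begin{corollary}\label{poles}
Let $g\in F^*$, and suppose that a nonzero constant multiple of $g$ takes $S$-integral values at almost all $P$. If $g$ has a pole at a prime of height one of $B$ lying over $\delta A$, then $N(\delta)=0$. Consequently $\Delta g\in B$ for some nonzero $\Delta\in A$ with $N(\Delta)=0$.
\end{corollary}

\begin{proof}
The hypothesis gives $0=N(1,g)=\sum_\fp\min(0,\ord_\fp g)N(\fp)$. Since $N(\fp)\geq0$, we have $N(\fp)=0$ at each pole of $g$, and so $N(\delta)=0$ by Theorem \ref{val}(b). As $B$ is normal, we may take for $\Delta$ a high power of the product of these $\delta$.
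\end{proof}

We will also use part (a) for other monomial coordinates. Let $x_j=u^{m_j}$, where $m_1,\ldots,m_n\in\ZZ^n$ are linearly independent. By \eqref{balance}, the vectors $(\nu_v(x_j))_j$ have sum zero and are not all zero. So $h(1:x_1(P):\cdots:x_n(P))/h(P)$ has a positive limit, and replacing the $u_j$ by the $x_j$ only rescales the $\nu_v$. Therefore
\begin{equation}\label{othercoords}
\nu_v\text{ is monomial on }k(x_1,\ldots,x_n)\text{ and is the only extension of its restriction.}
\end{equation}

\section{Proofs of the Main Theorems}\label{proofs}
We begin with the unit equations.

\begin{proof}[Proof of Theorem \ref{unit}]
Change the sign of $f_0$, put $u_0=1$, and write
\[
\Phi(T)=\sum_{i=0}^nf_i(T)u_i=\sum_{j=0}^db_jT^j,\qquad d=\max_i\deg f_i.
\]
Each $b_j$ is a linear form in $u_0,\ldots,u_n$, and $b_0b_d\neq0$. The polynomial $\Phi$ has degree one in $u_1,\ldots,u_n$, and the $f_i$ have no common zero, so $\Phi$ is absolutely irreducible. It defines a variety $U\subset\mathbb{A}^1\times\Gm^n$ on which $u_1,\ldots,u_n$ are algebraically independent. Moreover, the $b_j$ have no common prime factor in $A$, and $\Phi/b_d$ is the minimal polynomial of $t\in F$ over $K$.

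Suppose that the solutions are dense, and apply Section \ref{reform}. Fix $v\in S$. We have $\omega_v(b_j)\geq\mu_v$ for all $j$. If $i$ is an index with $\nu_v(u_i)=\mu_v$, then equality holds for $j=\deg f_i$. Since $f_i$ is nonconstant,
\begin{equation}\label{attained}
\omega_v(b_j)=\mu_v\quad\text{for some }j\geq1.
\end{equation}
Extend $\omega_v$ to an algebraic closure of $K$. By Theorem \ref{val}(a), every root of $\Phi$ has the same valuation $\tau=\nu_v(t)$. Hence
\[
\omega_v(b_j)\geq\omega_v(b_d)+(d-j)\tau\qquad(0\leq j\leq d),
\]
with equality for $j=0$. If $\tau<0$, then $\omega_v(b_j)>\omega_v(b_0)\geq\mu_v$ for all $j\geq1$, contrary to \eqref{attained}. So $\tau\geq0$, and then \eqref{attained} gives $\omega_v(b_d)=\mu_v$. Summing over $S$ and using \eqref{balance}, we get $N(b_d)=1$.

On the other hand, $t$ takes $S$-integral values. By Corollary \ref{poles}, $\Delta t\in B$ for some nonzero $\Delta\in A$ with $N(\Delta)=0$. The coefficients $\Delta^{d-j}b_j/b_d$ of the minimal polynomial of $\Delta t$ lie in $A$. Since the $b_j$ have no common prime factor, $b_d$ divides $\Delta^d$. Thus $N(b_d)\leq dN(\Delta)=0$, a contradiction.
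\end{proof}

For the other two theorems we need two standard lemmas. The first rests on Vojta's theorem \cite[Theorem 0.2]{Vo}: a closed subvariety of a semiabelian variety that has a Zariski-dense set of integral points is a translate of a semiabelian subvariety. For tori this is Laurent's theorem \cite{La}.

\begin{lemma}\label{reduction}
Let $X$ be a normal projective variety of dimension $n$. Let $D_1,\ldots,D_q$ be ample effective Cartier divisors, no two with a common component, whose numerical classes span a space of dimension $r\leq q-n$. Suppose that $U=X\setminus\bigcup D_i$ has a Zariski-dense $S$-integral set. Then $q=n+r$. Moreover, after a finite extension of $k$, there are algebraically independent units $u_1,\ldots,u_n$ on $U$ whose divisors are integral combinations of the $D_i$ and form a basis of the real space of numerically trivial combinations.
\end{lemma}

\begin{proof}
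Let $\tilde X\to X$ be a resolution on which the preimage $\tilde U$ of $U$ has normal crossings complement. Since $\tilde U\to U$ is proper and birational, $\tilde U$ has a dense set of integral points. Its image generates its quasi-Albanese variety, so by Vojta's theorem that variety has dimension at most $n$. This dimension is the sum of $h^1(\tilde X,\cO)$ and the rank of the group of numerically trivial divisors supported outside $\tilde U$. The rank is at least $q-r\geq n$. Hence $q-r=n$ and $h^1(\tilde X,\cO)=0$.

Every numerically trivial integral combination of the $D_i$ therefore has a principal multiple. This gives units $u_1,\ldots,u_n$ with the required divisors. They are multiplicatively independent modulo constants, so by Laurent's theorem they define a dominant map to $\Gm^n$.
\end{proof}

\begin{lemma}\label{extend}
Let $x_1,\ldots,x_n$ be a transcendence basis of $F$ over $k$, let $B'$ be the integral closure of $k[x_1,\ldots,x_n]$ in $F$, and let $\fm$ be a maximal ideal of $B'$ over the origin. Every monomial valuation of $k(x_1,\ldots,x_n)$ with nonnegative weights has an extension to $F$ that is nonnegative on $B'_\fm$.

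In particular, if $Q$ is a closed point of a normal variety $X$ with function field $F$, and $x_1,\ldots,x_n$ is a system of parameters at $Q$, then there is an extension that is nonnegative on $\cO_{X,Q}$.
\end{lemma}

\begin{proof}
The center $\fp$ of the valuation on $k[x_1,\ldots,x_n]$ is generated by the variables of positive weight. By the going-down theorem, there is a prime $\fq\subset\fm$ of $B'$ over $\fp$. Extend the valuation to a Galois closure of $F$ over $k(x_1,\ldots,x_n)$. The Galois group is transitive on the primes over $\fp$, so a conjugate of this extension has center $\fq$ on $B'$. It is nonnegative on $B'_\fq\supset B'_\fm$. In the second statement, the map $(x_1,\ldots,x_n)$ is quasi-finite near $Q$. So the $x_j$ form a transcendence basis, and $\cO_{X,Q}=B'_\fm$ for some $\fm$ by Zariski's Main Theorem.
\end{proof}

\begin{proof}[Proof of Theorem \ref{rank}]
Any $n$ of the ample divisors $D_i$ meet. Their intersection misses the remaining $D_i$, so it is finite. It follows that no two of the $D_i$ have a common component. For each set $J$ of $n$ indices, choose a closed point $Q_J\in\bigcap_{j\in J}D_j$.

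Suppose that $U=X\setminus\bigcup D_i$ has a dense $S$-integral set. By Lemma \ref{reduction} we have $q=n+r$, and after enlarging $k$ and $S$ we may apply Section \ref{reform} to the units given there. Define $e_1,\ldots,e_q\in\ZZ^n$ by
\[
\dv(u^m)=\sum_i\langle m,e_i\rangle D_i.
\]
The $e_i$ span $\RR^n$. A relation $\sum c_ie_i=0$ holds exactly when $c_i=\eta(D_i)$ for some linear functional $\eta$ on the span of the numerical classes of the $D_i$. Intersection with a curve gives a functional $\eta^+$ that is positive on every $D_i$. So these classes generate a pointed polyhedral cone $\sigma$ of dimension $r$.

Let $a_{v,i}\geq0$ be the value of $\nu_v$ on a local equation of $D_i$ at the center of $\nu_v$ on $X$. Then $w_v=\sum_ia_{v,i}e_i$. We claim that
\begin{equation}\label{positive}
\text{for each $i$ there is a $v\in S$ with $a_{v,i}>0$.}
\end{equation}
Otherwise every $g\in H^0(X,\kappa D_i)$, for $\kappa\geq1$, has $\nu_v(g)\geq0$ for all $v\in S$. Since $g$ is regular on $U$, we get $h(g(P))=o(h(P))$. For large $\kappa$ these functions generate $F$, and so $h(P)=o(h(P))$, which is absurd.

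\emph{Step 1. For each $v\in S$, every extremal ray of $\sigma$ contains the class of some $D_i$ with $a_{v,i}=0$.}

Choose a functional $\eta\geq0$ on $\sigma$ that vanishes exactly on the given ray. Let $\alpha$ be the least value of $a_{v,i}/\eta^+(D_i)$ among the $D_i$ on the ray, attained at $i=i_0$. For large $\beta$, the numbers
\[
a_{v,i}-\alpha\eta^+(D_i)+\beta\eta(D_i)\qquad(1\leq i\leq q)
\]
are nonnegative, and the one with index $i_0$ is zero. Hence $w_v$ is a nonnegative combination of the $e_i$ with $i\neq i_0$. These vectors span $\RR^n$, because of the relation given by $\eta^+$. By Carath\'eodory's theorem, $w_v$ is a nonnegative combination of a basis $(e_j)_{j\in J}$ with $i_0\notin J$.

Let $(m_j)_{j\in J}$ be a positive integral multiple of the dual basis that lies in $\ZZ^n$, and put $x_j=u^{m_j}$. Then $\nu_v(x_j)\geq0$, and $x_j$ is a local equation at $Q_J$ of a positive multiple of $D_j$. So the $x_j$ form a system of parameters at $Q_J$. By Lemma \ref{extend} and \eqref{othercoords}, $\nu_v$ is nonnegative on $\cO_{X,Q_J}$. Since $Q_J\notin D_{i_0}$, we get $a_{v,i_0}=0$. This completes Step 1.

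By Step 1 and \eqref{positive}, every extremal ray contains the classes of at least two of the divisors. Choose a facet of $\sigma$. Let $I$ be the set of indices of the divisors on this facet, and let $I'$ be the set of remaining indices. The facet has at least $r-1$ extremal rays. Since $r\geq2$, we have $\#I\geq2r-2\geq r$, and so $\#I'\leq n$. A functional defining the facet gives a relation $\sum c_ie_i=0$ with $c_i>0$ on $I'$ and $c_i=0$ on $I$. Up to scalars this is the only relation supported on $I'$. So the span $W$ of the $e_i$ with $i\in I'$ has dimension $\#I'-1$.

\emph{Step 2. Every $w_v$ lies in $W$.}

Choose $I_0\subset I$ such that the $e_i$ with $i\in I_0$ form a basis of $\RR^n/W$. For $l\in I_0$, the set $J=I'\cup(I_0\setminus\{l\})$ has $n$ elements, and the $e_j$ with $j\in J$ span a hyperplane $W_J$. These hyperplanes intersect in $W$. It therefore suffices to prove that $w_v\in W_J$.

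Let $x_j$ be a local equation of $D_j$ at $Q_J$, for $j\in J$. For large $\kappa$ there is a function $g\in H^0(X,\kappa\sum_iD_i)$ such that $g\prod_{j\in J}x_j^\kappa$ is a unit at $Q_J$. By Corollary \ref{poles}, $\Delta g\in B$ for some nonzero $\Delta\in A$ with $N(\Delta)=0$.

Let $w=\sum_{j\in J}a_je_j$ with all $a_j\geq0$. For each $\beta\geq0$, Lemma \ref{extend} gives a valuation $\nu^\beta$ of $F$, nonnegative on $\cO_{X,Q_J}$, with $\nu^\beta(x_j)=a_j+\beta c_j$. Then $\nu^\beta(u^m)=\langle m,w\rangle$ for all $\beta$. Since $\Delta g$ is integral over $A$, it follows that $\nu^\beta(\Delta g)$ is bounded below as $\beta\to\infty$. But $\nu^\beta(g)\to-\infty$, and so $\nu^\beta(\Delta)\to\infty$. This is possible only if $\langle\,\cdot\,,w\rangle$ attains its minimum on $\Supp\Delta$ at least twice.

The cone generated by the $e_j$ with $j\in J$ is thus covered by the finitely many hyperplanes $(m-m')^\perp$, where $m,m'\in\Supp\Delta$ are distinct. So $W_J$ is one of these hyperplanes. By \eqref{flat}, each of them contains every $w_v$. This completes Step 2.

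By Step 2, the vector $(a_{v,i})_i$ differs from a relation among the $e_i$ by a vector supported on $I'$. So there is a functional $\eta_v$ with $a_{v,i}=\eta_v(D_i)$ for all $i\in I$. Fix an extremal ray of the facet. By Step 1, every $\eta_v$ vanishes on this ray. If $D_i$ lies on the ray, then $a_{v,i}=0$ for all $v\in S$, contrary to \eqref{positive}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{common}]
Since any $n$ of the ample divisors $D_i$ meet in a finite set, no two have a common component. We apply Lemma \ref{reduction} with $r=1$, and enlarge $k$ so that the points of $Z$ are rational. After replacing the $D_i$ by multiples, we have $D_i=\dv s_i$ for sections $s_i$ of a single ample line bundle $L$. The functions $u_i=s_i/s_0$ with $i\geq1$ are algebraically independent. We enlarge $S$ and apply Section \ref{reform} to them. A form in the coordinates $y_0,\ldots,y_n$ of $\PP^n$ is regarded as an element of $A$ by substituting $y_i=u_i$, where $u_0=1$.

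Let $\Gamma$ be the normalization of the graph of $(s_0:\cdots:s_n)$, with projections $\rho:\Gamma\to X$ and $\pi:\Gamma\to\PP^n$. Let $o_j\in\PP^n$ be the point whose only nonzero coordinate is $y_j$, and put $Z_j=\rho(\pi^{-1}(o_j))$. The equations $y_is_j=y_js_i$ hold on the graph, so
\begin{equation}\label{Zj}
\Bigl(\bigcap_{i\neq j}D_i\Bigr)\setminus Z\ \subset\ Z_j\ \subset\ \bigcap_{i\neq j}D_i.
\end{equation}
In particular each $Z_j$ is finite.

The graph is the blow-up of the base ideal, which is supported on the finite set $Z$. Its fiber over a point $Q\in Z$ therefore has dimension $n-1$, and this fiber embeds in $\PP^n$. So there is a prime divisor $E_Q$ of $\Gamma$ such that $\rho(E_Q)=\{Q\}$ and $\pi(E_Q)$ is a hypersurface. Let $G_Q$ be the irreducible form defining this hypersurface. We claim that
\begin{equation}\label{GQ}
N(G_Q)=0.
\end{equation}
This is clear if $G_Q$ is a coordinate. Otherwise $\ord_{E_Q}$ is the valuation of a prime of height one of $B$ over $G_QA$. If $s\in H^0(X,L^\kappa)$ does not vanish at $Q$, where $\kappa\geq1$, then $s/s_0^\kappa$ is regular on $X\setminus\bigcup D_i$ and has a pole along $E_Q$. So \eqref{GQ} follows from Corollary \ref{poles}.

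\emph{Step 1. Every $Q\in Z$ is the center on $X$ of some $\nu_v$.}

Suppose that $Q$ is not. For large $\kappa$, we can choose $s,s'\in H^0(X,L^\kappa)$, neither vanishing at the center of any $\nu_v$, such that $s$ vanishes at no point of $Z_0\cup\cdots\cup Z_n$ and $s'(Q)=0$. Here a center is understood as a scheme-theoretic point. Then $\nu_v(s'/s)=0$ for all $v\in S$, and Theorem \ref{val}(a) gives $\omega_v(\Nm_{F/K}(s'/s))=0$.

Up to a constant this norm is $G'/G$, where $G$ and $G'$ are forms of the same degree defining $\pi_*\rho^*\dv s$ and $\pi_*\rho^*\dv s'$. By the choice of $s$, we have $G(o_j)\neq0$ for all $j$. So $G$ contains a pure power of every variable, and
\[
\omega_v(G')=\omega_v(G)=\mu_v\deg G=\mu_v\deg G'.
\]
Every form $H$ satisfies $\omega_v(H)\geq\mu_v\deg H$, so equality holds for each factor of $G'$. Since $s'(Q)=0$, one such factor is $G_Q$. By \eqref{balance} we obtain $N(G_Q)=\deg G_Q>0$, contrary to \eqref{GQ}.

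\emph{Step 2. Let $J_v=\{j\mid\nu_v(u_j)=\mu_v\}\subset\{0,\ldots,n\}$. If $Q\in Z$ is the center of $\nu_v$, then $Z_j=\{Q\}$ for every $j\in J_v$.}

The functions $x_i=u_i/u_j$, for $i\neq j$, are coordinates on the chart $y_j\neq0$ with origin $o_j$. In these coordinates $\omega_v$ is monomial with nonnegative weights. Let $B'$ be the integral closure in $F$ of the polynomial ring in the $x_i$, and let $\Gamma_j\subset\Gamma$ be the preimage of the chart. The map $\Gamma_j\to\Spec B'$ is proper and birational, so its fibers are connected.

The center of $\nu_v$ on $\Gamma$ lies in $\Gamma_j$. Let $C$ be its closure there, so that $\rho(C)=\{Q\}$. The image of $C$ in $\Spec B'$ is closed. By Lemma \ref{extend} and Theorem \ref{val}(a), it contains every point over the origin. Thus every connected component of $\pi^{-1}(o_j)$ meets $C$. As $Z_j$ is finite, $\rho$ maps each of these components to a point, which must be $Q$. This completes Step 2.

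Since $Z$ is nonempty, Steps 1 and 2 give an index $j$ with $Z_j\subset Z$. By \eqref{Zj}, the divisors $D_i$ with $i\neq j$ meet only in $Z$.

Finally, suppose that $Z$ contains three distinct points $Q,Q',Q''$. By Step 1, $Q'$ and $Q''$ are the centers of $\nu_{v'}$ and $\nu_{v''}$ for some $v',v''\in S$. Choose $j'\in J_{v'}$ and $j''\in J_{v''}$. By Step 2, $Z_{j'}=\{Q'\}$ and $Z_{j''}=\{Q''\}$. Neither set contains $Q$, so $G_Q$ vanishes at neither $o_{j'}$ nor $o_{j''}$. Hence $G_Q$ contains pure powers of both $y_{j'}$ and $y_{j''}$. By \eqref{GQ} and \eqref{flat}, we have $\nu_{v'}(u_{j''})=\nu_{v'}(u_{j'})$, that is, $j''\in J_{v'}$. Step 2 now gives $Z_{j''}=\{Q'\}$, a contradiction. Therefore $\#Z\leq2$.
\end{proof}

\end{document}
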